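\documentclass[oneside]{amsbook}
\usepackage{amssymb}
\renewcommand{\thechapter}{\Roman{chapter}}
\numberwithin{section}{chapter}
\numberwithin{equation}{section}
\newcommand{\T}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\im}{Im}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{maintheorem}{Theorem}
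\renewcommand{\themaintheorem}{\Alph{maintheorem}}

\title{Two-dimensional Calabi--Yau categories admitting a stability condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frontmatter
\begin{abstract}
We consider connected smooth proper dg categories over $\C$ whose Serre functor is the shift by two and which carry Bridgeland stability conditions with proper moduli spaces. We prove that such a category is the derived category of a twisted K3 or abelian surface if and only if its numerical Euler form represents zero. This is automatic when the numerical Grothendieck group has rank at least five. More generally, the existence theorem for stable sheaves on K3 and abelian surfaces holds in every such category. As a consequence, twisted surfaces are dense in every geometric family of these categories with non-constant periods.
\end{abstract}
\maketitle
\tableofcontents

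\chapter*{Notations and conventions}
We work over $\C$, and all functors are derived. Throughout, $\T$ is the category of perfect modules over a smooth and proper dg algebra $R$, and $A=HH^*(\T)$ is its Hochschild cohomology. We write $\hom$ and $\ext^i$ for dimensions, $\chi$ for the Euler form, and $N$ for $K_0(\T)$ modulo the radical of $\chi$. On $N$ we put $(u,v)=-\chi(u,v)$ and $v^2=(v,v)$.

A \emph{twisted surface} is a category $D^b(S,\alpha)$, where $S$ is a projective K3 or abelian surface and $\alpha$ is a Brauer class on $S$.

\chapter*{Introduction}
Reiten and Van den Bergh \cite{RV} set out to describe the linear categories that share the formal properties of coherent sheaves on a smooth proper variety, and they settled the noetherian case in dimension one. In particular, a connected saturated noetherian hereditary category comes from a finite quiver or from a hereditary order on a curve. Van Roosmalen removed the noetherian hypothesis from this statement, up to derived equivalence \cite{vR2}. He also showed that only elliptic curves and tubes occur when the Serre functor is the shift by one \cite{vR1}.

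This paper takes up the same problem in dimension two, for trivial canonical class. We impose the following conditions.
\begin{itemize}
\item $\T$ is a \emph{CY2 category}. This means that $R^*\cong R[2]$ as bimodules, so that the Serre functor is $[2]$, and that $\T$ is connected in the sense that $A^0=\C$ and $A^i=0$ for $i<0$.
\item $\T$ is \emph{polarized}. This means that we are given a connected component $\Sigma$ of the space of numerical stability conditions with the support property \cite{Br1}, subject to one requirement. For each $\sigma\in\Sigma$, the semistable objects of given phase and given class $v$ form an open substack $\fM_\sigma(v)$ of the stack of objects \cite{TV}, which is of finite type and has a proper good moduli space.
\end{itemize}
The second condition replaces the noetherian hypothesis of \cite{RV}: rational members of $\Sigma$ have noetherian hearts, and this is where our proof starts. Halpern-Leistner and Robotis \cite{HLR} derive the requirement on moduli spaces from a bound on $\Hom$-spaces in terms of mass, which they conjecture to hold for all stability conditions on smooth proper categories.

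The standard examples are the following.
\begin{itemize}
\item[(a)] Twisted surfaces \cite{Br2,HMS,To}.
\item[(b)] Kuznetsov components of cubic fourfolds \cite{BL}.
\item[(c)] Kuznetsov components of Gushel--Mukai varieties of even dimension \cite{PPZ}.
\end{itemize}
The general member of (b) or (c) is not a twisted surface. Kuznetsov \cite{Ku} has raised the possibility that further CY2 categories lead to new hyperk\"ahler varieties. Our main result determines when a category is of type (a).

\begin{maintheorem}\label{A}
A polarized CY2 category is a twisted surface if and only if there is a non-zero $v\in N$ with $v^2=0$. In particular, every polarized CY2 category with $\rk N\ge5$ is a twisted surface.
\end{maintheorem}

The difficulty is that an abstract category has no visible points. We obtain them from a general existence theorem. Call $\sigma$ \emph{generic} if non-proportional classes have $\R$-independent central charges.

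\begin{maintheorem}\label{B}
Let $\T$ be a polarized CY2 category.
\begin{enumerate}
\item The dimensions of $A^0,\dots,A^4$ are either $1,0,22,0,1$ (``K3 type'') or $1,4,6,4,1$ (``abelian type''). The lattice $N$ has signature $(2,\rk N-2)$.
\item Let $v\in N$ be primitive and $\sigma\in\Sigma$ generic. A $\sigma$-stable object of class $v$ exists if and only if $v^2\ge-2$ in K3 type, and $v^2\ge0$ in abelian type.
\item If moreover $v^2=2n-2>0$, then each connected component of the moduli space has the same complex cohomology algebra, Hodge numbers and Chern numbers as $\Hilb^n(S)$ for a K3 surface $S$, respectively as $\Hilb^{n-1}(S)\times\hat S$ for an abelian surface $S$.
\end{enumerate}
\end{maintheorem}

For twisted surfaces, part (2) is due to Mukai, Yoshioka and others \cite{Mu,Yo,To,BM,MYY}. For (b) and (c), Theorems \ref{A} and \ref{B} are contained in \cite{AT,Hu,BL,PPZ}. Those proofs use special geometry to deform the category to a twisted surface, and such a deformation is also a hypothesis in Perry's integral Hodge theorem for CY2 categories \cite{Pe}. We do not deform $\T$ at all. This lets us reverse the usual order of argument and prove that the deformation exists.

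\begin{maintheorem}\label{C}
Let $\mathcal X\to B$ be a smooth projective morphism to a smooth connected variety, and let $\T\subset D^b(\mathcal X)$ be a $B$-linear admissible subcategory whose fibres are CY2 categories admitting a polarization. Assume that the variation of Hodge structure $K_0^{\mathrm{top}}(\T_t)_\Q$ is not locally constant. Then the points $t$ for which $\T_t$ is a twisted surface are dense in $B(\C)$ in the classical topology.
\end{maintheorem}

Thus a new deformation type can never appear in a family of this kind. We do not prove that a polarization always survives a deformation. So it remains open whether \emph{every} polarized CY2 category with anisotropic $N$, necessarily of rank $2$, $3$ or $4$, deforms to a twisted surface.

The main steps of the proof are as follows.
\begin{enumerate}
\item In Chapters \ref{I} and \ref{II} we show that all tautological integrals on a compact moduli space agree with those on a surface. The tool is an explicit formula for contraction with the Poisson bivector.
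\item In Chapter \ref{III} we use a noetherian heart to find one compact moduli space. We then prove a Hodge index theorem, and show that suitable objects of large class deform to stable ones.
\item In Chapter \ref{IV} we descend from large classes to arbitrary ones. Given $b$, we find stable objects of large classes $v$ and $v+b$. A Chern class, which by step (1) may be computed on a surface, forces a non-zero map between two of them. Its cone is stable of class $b$.
\end{enumerate}

Several ingredients are borrowed. The formula for the diagonal is Markman's \cite{Ma}; it was applied to CY2 categories in \cite{FLV}. The view of the shifted tangent bundle as a metric Lie algebra comes from \cite{Ka}, and the commutator that produces the number $22$ is reminiscent of the computation of the critical dimension in \cite{GGRT}. We use the positivity argument of \cite{AP,BM} and the wall-crossing argument of \cite{Jo,To}. Dimension counts like ours occur in \cite{Yo,CB}, and adjacent pairs of classes are used in \cite{Yo,LLPZ}.

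\mainmatter

\chapter{Serre duality in families}\label{I}
From now on $\T$ is a CY2 category. In this chapter we establish a Riemann--Roch formula for families of objects and apply it to compact moduli spaces. No stability condition is needed until Chapter \ref{III}.

\section{The Cardy condition}
A \emph{family} over a smooth Deligne--Mumford stack $Y$ is a perfect $R\otimes\cO_Y$-module.  Two families have a perfect complex $\sHom(E,F)$ on $Y$, and $A$ acts centrally on $\sEnd(E)$. Serre duality gives a trace $\tr:\sEnd(E)\to\cO[-2]$ such that $\tr(fg)$ is a symmetric perfect pairing between $\sHom(E,F)$ and $\sHom(F,E)$. Let $\sum e_i\otimes e^i$ be the inverse copairing. Formulas with elements stand for identities between morphisms in the symmetric monoidal category $D(Y)$, with Koszul signs understood.

Over a point, the next lemma is the Cardy condition of \cite{CW,PV}.

\begin{lemma}\label{cardy}
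There is a linear form $\varepsilon$ on $A$, supported on $A^4$, such that $\varepsilon(\xi\eta)$ is non-degenerate, and there are $A$-linear maps $z:\sEnd(E)\to A[2]\otimes\cO$ with $\tr=\varepsilon z$, such that
\[
\sum e_i\,y\,e^i=z(y)\cdot\mathrm{id}_F
\]
as maps $\sEnd(E)\to\sEnd(F)[2]$.
\end{lemma}
\begin{proof}
For a bimodule $P$ put $h(P)=R\otimes_{R^e}P$. As $R$ is smooth and proper, $\RHom_{R^e}(R,R^e)$ is inverse to $R^*\cong R[2]$. Hence $h(P)\cong\RHom_{R^e}(R,P)[2]$, naturally in $P$, and $h(R)=A[2]$. The duality between $A$ and $h(R^*)=A[4]$ defines $\varepsilon$.

Let $E^\vee$ be the $R$-linear dual and $E^*\cong E^\vee[2]$ the $\cO$-linear dual. Then $\sEnd(E)=h(E^\vee\otimes E)$. Define $z=h(\mathrm{ev})$, where $\mathrm{ev}:E^\vee\otimes E\to R$ is evaluation. This map is $A$-linear, and $\varepsilon z$ is the Serre trace. If $\rho:R\to F^*\otimes F$ is the action, then $h(\rho)$ is $\xi\mapsto\xi\cdot\mathrm{id}_F$.

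Bimodule maps $E^\vee\otimes E\to F^*\otimes F$ correspond to sections of $\sHom(E,F)^*\otimes\sHom(E,F)$. The map $\rho\circ\mathrm{ev}$ corresponds to the identity of $\sHom(E,F)$, that is, to the copairing. Applying $h$ gives the formula.
\end{proof}

So $A$ lives in degrees $0,\dots,4$. Let $\omega\in A^4$ satisfy $\varepsilon(\omega)=1$. Let $x\in\Ext^1(E,E\otimes\Omega_Y^1)$ be the Atiyah class, and put
\[
z_k=z(x^k),\qquad \tau_k(\xi)=\tr(x^k\xi)=\varepsilon(z_k\xi),\qquad \tau=\sum_k\tau_k/k!.
\]
For $\xi\in A^j$ we have $\tau_k(\xi)\in H^{k+j-2}(\Omega^k)$. The Atiyah class of $\sHom(E,F)$ is $f\mapsto x_Ff-fx_E$. Taking the trace of its exponential and using Lemma \ref{cardy}, we get
\begin{equation}\label{RR}
\ch\sHom(E,F)=\varepsilon\bigl(z(e^{-x_E})\,z(e^{x_F})\bigr).
\end{equation}
In particular the Chern character $\nu_E=z(\mathrm{id}_E)\in A^2$ of an object satisfies $\varepsilon(\nu_E\nu_F)=\chi(E,F)$. It follows that $N$ is free of finite rank.

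The $2$-form $\tr(x^2)$ is the pullback of the Serre pairing on $\Ext^1$ under the Kodaira--Spencer map. Since traces are additive, \emph{the $2$-form of a filtered family is the sum of the $2$-forms of its graded pieces}.

\section{Complete families}
A \emph{complete family} consists of a connected smooth proper algebraic space $M$ of positive dimension and a family $E$ on a $\mu_m$-gerbe over $M$, for some $m$, such that
\begin{itemize}
\item[(F1)] $\Hom(E_t,E_{t'}[i])=0$ for $i\le0$, except that $\Hom(E_t,E_t)=\C$;
\item[(F2)] the Kodaira--Spencer maps $T_tM\to\Ext^1(E_t,E_t)$ are bijective.
\end{itemize}
Then $\tr(x^2)$ is symplectic and $\dim M=2n$ is even. The gerbe has the same cohomology as $M$, and we suppress it from the notation. As $M$ is Moishezon, it has a Hodge decomposition. We identify $\bigoplus H^q(\Omega^p)$ with $H^*(M,\C)$ in such a way that Chern characters of perfect complexes become the topological ones. In particular they are real.

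By \emph{twisting} a Chern character we mean multiplying it by $e^\gamma$ with $\gamma\in H^2$. In rank $k\geq 0$ this does not change $c_{k+1}$, and if $c_{k+1}=0$ it does not change $c_{k+2}$.

\begin{lemma}\label{diag}
Let $F=\sHom(\mathrm{pr}_1^*E,\mathrm{pr}_2^*E)$ on $M\times M$.
\begin{enumerate}
\item The class $-F$ has rank $2n-2$. We have $c_{2n-1}(-F)=0$, and $c_{2n}(-F)$ is the class of the diagonal. The same holds after any twist.
\item If $n=1$, then $\T$ is a twisted surface $D^b(M,\alpha)$, and the $E_t$ are its skyscraper sheaves.
\end{enumerate}
\end{lemma}
\begin{proof}
We follow \cite{Ma}. Off the diagonal, $F[1]$ is a vector bundle. Near a point of the diagonal, $F$ is a complex $\cO\to\cO^{2n}\to\cO$ in degrees $0,1,2$. The identity and the trace show that both maps vanish on the diagonal. By (F2) and Serre duality, the entries of each map generate its ideal.

Blow up the diagonal, with exceptional divisor $D$. The pullback of $-F$ has class $U+\cO_D(D)-\cO_D$, where $U$ is a bundle of rank $2n-2$. Its total Chern class is therefore $c(U)(1-D^2)$. On a fibre $\mathbb P^{2n-1}$ of $D$, with hyperplane class $h=-D$, the bundle $U$ is the cohomology of $\cO(-1)\to\cO^{2n}\to\cO(1)$. So $c_{2n-2}(U)=h^{2n-2}$ there. Pushing forward gives (1).

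If $n=1$, then $M$ is a K3 or abelian surface, and the local complex is the Koszul complex of the diagonal. Hence $E$ defines a fully faithful functor $D^b(M,\alpha)\to\T$. Its image is admissible. Since the Serre functor is a shift, the image is a direct factor, and since $A^0=\C$ it is all of $\T$.
\end{proof}

\chapter{Tautological classes}\label{II}
In this chapter we fix a complete family with $n\ge2$. We determine the algebra $A$, and then the cohomology algebra $H=H^*(M,\C)$ together with the classes $\tau_k(\xi)$.

\section{Contraction with the Poisson bivector}
Put
\[
\nu=\nu_{E_t},\qquad r=\varepsilon(\nu^2)=2-2n,\qquad W=\nu^\perp\subset A^2,\qquad p_k=\tau_k(1),\qquad s=\tau_0(\omega).
\]
Then $z_0=s+\nu$ modulo $H^{0,1}\otimes A^1$. By \eqref{RR}, $\tau(\nu)=\ch\sHom(E_t,E)$ is real. We replace $x$ by $x-\tau_1(\nu)/r$. This twists all Chern characters by real classes, and it achieves
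\[
\tau_1(\nu)=0 .
\]

Let $\fg=T_M[-1]$. We regard $H=\Hom^*(\cO,\operatorname{Sym}\fg^*)$ as an algebra of polynomial functions on $\fg$, and $x$ as a map $\fg\to\sEnd(E)$. Then $p_2$ is a non-degenerate quadratic form on $\fg$. Let $\Delta:H^{p,q}\to H^{p-2,q}$ be its Laplacian, which is contraction with the Poisson bivector. It is $H^{0,*}$-linear. Define the biderivation $\Gamma$ by
\[
\Delta(fg)=\Delta(f)g+f\Delta(g)+2\Gamma(f,g).
\]
We have $\Delta p_2=-4n$, and $\Gamma(p_2,f)=2pf$ for $f\in H^{p,q}$. So $[\Delta,p_2]=4(p-n)$, and $\Delta$ and $p_2$ generate an action of $\mathfrak{sl}_2$. In particular $\Delta^n:H^{2n,q}\to H^{0,q}$ is bijective.

Complex conjugation gives a second action, generated by $\bar\Delta$ and $\bar p_2$. The operator $\Delta$ commutes with $\bar p_2$ and with the degree $q$. It is thus a highest weight vector of weight zero for the second action on $\operatorname{End}(H)$, so
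\begin{equation}\label{commute}
\Delta\bar\Delta=\bar\Delta\Delta .
\end{equation}

\begin{lemma}\label{formulas}
For $\xi,\eta\in A$ we have
\begin{align*}
\frac{\Gamma(\tau_j(\xi),\tau_k(\eta))}{jk}={}&\tau_{j+k-2}(\xi\eta)
-\frac1r\Bigl(\tau_{j-1}(\xi)\tau_{k-1}(\nu\eta)\\
&\qquad+\tau_{j-1}(\nu\xi)\tau_{k-1}(\eta)-s\,\tau_{j-1}(\xi)\tau_{k-1}(\eta)\Bigr),\\
\Delta\tau_k(\xi)={}&k\sum_{i+j=k-2}\varepsilon(z_iz_j\xi)
-\frac{k(k-1)}r\bigl(2\tau_{k-2}(\nu\xi)-s\,\tau_{k-2}(\xi)\bigr).
\end{align*}
\end{lemma}
\begin{proof}
By (F1) and (F2) we have $\sEnd(E)=\fg\oplus\cO\cdot1\oplus\cO[-2]\cdot\nu$. The last two summands are orthogonal to $\fg$, because $\tau_1(1)=\tau_1(\nu)=0$. Their Gram matrix is $\left(\begin{smallmatrix}0&r\\r&rs\end{smallmatrix}\right)$. Hence the copairing of $\fg$ is
\[
\sum e_i\otimes e^i-\tfrac1r(1\otimes\nu+\nu\otimes1-s\,1\otimes1).
\]
The derivative of $\tr(x^k\xi)$ in the direction $e$ is $k\tr(x^{k-1}\xi e)$. The second derivative in the directions $e,e'$ is $k\sum_{i+j=k-2}\tr(e\,x^i e'x^j\xi)$. Now insert the copairing. For the first formula use $\sum\tr(fe_i)\tr(e^ig)=\tr(fg)$. For the second use Lemma \ref{cardy}.
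\end{proof}

We record two special cases. First,
\begin{equation}\label{GW}
\Gamma(\tau_1(\xi),\tau_1(\eta))=\varepsilon(\xi\eta)\,s\qquad(\xi\in W,\ \eta\in A^2).
\end{equation}
Second, for $\xi\in A^1$ the operator $\iota_\xi=\Gamma(\tau_1(\xi),-)$ is contraction with a vector field. Put $\beta_\xi=\tau_0(\nu\xi)/r\in H^{0,1}$ and $D_\xi=\iota_\xi+\beta_\xi$. Then
\begin{equation}\label{D}
D_\xi\,\tau(\eta)=\tau(\xi\eta)\qquad(\eta\in A).
\end{equation}

\section{The real structure}
\begin{lemma}\label{real}
The classes $\tau_k(\xi)$ generate $H$. The map $\tau$ is injective and its image is stable under conjugation. The induced involution of $A$ sends $A^j$ to $A^{4-j}$, and the form $\varepsilon(\xi\eta)$ on $A^{\mathrm{even}}$ is real. We have $\bar1=\kappa\omega$ for a real number $\kappa\ne0$ that does not depend on the complete family.
\end{lemma}
\begin{proof}
Let $J=\ker\tau$, a graded subspace of $A$. By \eqref{RR}, the right K\"unneth factors of $\ch F$ span $V=\tau(J^\perp)$. So $V$ is real. By Lemma \ref{diag}, the homogeneous components of its elements generate $H$.

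Suppose that $\omega\in J$. Then $J^\perp\subset A^{\ge1}$, so $p_2$ is a sum of products of $1$-forms $\tau_1(\xi)$ with $\xi\in A^1$. These forms therefore span each cotangent space. Their $\Gamma$-products are constants, so we can choose $\xi_1,\dots,\xi_{2n}\in A^1$ such that the $\iota_j=\iota_{\xi_j}$ are the contractions with a global frame. Let $(\alpha_j)$ be the dual frame, and put $\gamma=\sum\alpha_j\beta_{\xi_j}$. Then $\iota_je^\gamma=e^\gamma D_{\xi_j}$, and \eqref{D} gives
\[
\iota_i\iota_j\bigl(e^\gamma\tau(\nu)\bigr)=e^\gamma\tau(\xi_i\xi_j\nu)=0 .
\]
Hence $e^\gamma\tau(\nu)=r+\ell$ with $\ell\in H^{1,1}$. So a twist of $-\sHom(E_t,E)$ has total Chern class $e^{-\ell}$. Then $c_{2n-1}=0$ forces $c_{2n}=0$, contradicting Lemma \ref{diag}.

Thus $\omega\notin J$, which means $1\in J^\perp$. The conjugate of $\tau(1)\ne0$ lies in $V$, so by its Hodge type it equals $\kappa\tau(\omega)$ with $\kappa\ne0$. In particular
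\begin{equation}\label{bars}
\bar p_2=2\kappa s,\qquad \bar p_4=12\kappa\,\tau_2(\omega),\qquad s^n\ne0 .
\end{equation}
Let $0\ne\xi\in J$ have degree $1$, $2$ or $3$, and choose $\eta$ with $\xi\eta=\omega$. In degree $3$, \eqref{D} gives $\tau(\omega)=0$. In degree $2$ we have $\xi\in W$, and \eqref{GW} gives $s=0$. In degree $1$, \eqref{D} gives $s=\beta_\xi\tau_0(\eta)$, so $s^2=0$. Each case contradicts \eqref{bars}. Hence $J=0$ and $V=\tau(A)$.

Finally, let $E'$ be any complete family of dimension at least four, possibly $E$ itself. By \eqref{RR}, the reality of $\ch\sHom(E,E')$ says that the copairing of $A^{\mathrm{even}}$ is fixed by the tensor product of the two involutions. So the form is real and the involutions agree on $A^{\mathrm{even}}$. This gives the claims about $\kappa=\varepsilon(1\cdot\bar1)$.
\end{proof}

\section{Hochschild cohomology}
\begin{proposition}\label{types}
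Either $A^1=0$ and $\dim A^2=22$, or $\dim A^1=4$ and $A=\bigwedge A^1$.
\end{proposition}
\begin{proof}
\emph{Case $A^1=0$.} Put $c=\dim A^2$, $u=\tau_2(\nu)$ and $Q=\varepsilon(z_1^2)$. Then $Q=\sum\tau_1(\xi_i)\tau_1(\xi^i)$ for dual bases of $W$. The classes $u$, $Q$ and $sp_2$ are real. Lemma \ref{formulas} gives
\begin{gather*}
\Delta p_2=2r-4,\qquad \Delta(p_2^2)=4rp_2,\qquad \Delta u=(4r-2)s,\qquad \Delta Q=2(c-1)s,\\
\Delta\tau_2(\omega)=\Bigl(2+\frac2r\Bigr)s^2,\qquad
\Delta p_4=\Bigl(8+\frac{12}r\Bigr)sp_2+\Bigl(8-\frac{24}r\Bigr)u+4Q .
\end{gather*}
In particular $\Delta p_4$ is real, so
\[
\Delta\bar\Delta\bar p_4=\Delta\Delta p_4=8(6r-16+c)\,s .
\]
By \eqref{bars} we have $\bar\Delta(s^2)=2rs/\kappa$, and hence
\[
\bar\Delta\Delta\bar p_4=12\kappa\Bigl(2+\frac2r\Bigr)\bar\Delta(s^2)=48(r+1)\,s .
\]
Now \eqref{commute} gives $c=22$.

\emph{Case $d=\dim A^1>0$.} We have $2\iota_\xi=[\Delta,\tau_1(\xi)]$. By \eqref{commute}, $\iota_\xi$ therefore commutes with $\bar\Delta$ and anticommutes with each $\bar\iota_\eta$. Hence
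\[
D_\xi\bar D_\eta+\bar D_\eta D_\xi=\iota_\xi(\bar\beta_\eta)+\bar\iota_\eta(\beta_\xi)=:h(\xi,\eta)
\]
is a scalar. Evaluating on $\tau(1)$, we see that $h(\xi,\eta)\cdot1$ is the conjugate of $\eta\bar\xi\in A^4$. So $h$ is non-degenerate.

Thus $A$ is a module over a non-degenerate Clifford algebra, and therefore it is graded free over $\bigwedge A^1$. Its Poincar\'e polynomial is $(1+t)^d$ times a palindromic polynomial of degree $4-d$ without linear term. This excludes $d=3$. It also excludes $d=1$, since $0\ne\nu\in A^2$. It remains to exclude $d=2$.

Let $\xi_1,\xi_2$ be a basis of $A^1$. Put $\mu=\xi_1\xi_2\ne0$, $\alpha_j=\tau_1(\xi_j)$, $\iota_j=\iota_{\xi_j}$ and $\lambda=\iota_1\alpha_2=-\iota_2\alpha_1$. The $\alpha_j$ span $H^{1,0}$ and $h\ne0$, so $\lambda\ne0$. The operator
\[
\Delta_0=\Delta+\tfrac2\lambda\,\iota_1\iota_2
\]
commutes with multiplication by $H^1$ and with $\bar\Delta_0$. So $\bar\Delta_0\Delta_0:H^{2,2}\to\C$ is real. For $\xi\in A^2$, Lemma \ref{formulas} gives
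\[
\Delta_0\tau_2(\xi)\equiv\varepsilon\Bigl(\bigl((4-\tfrac2r)\nu+\tfrac4\lambda\mu\bigr)\xi\Bigr)s\pmod{H^{0,1}\cdot H^{0,1}} .
\]
Moreover $\Delta_0p_2=4-4n$, so $\bar\Delta_0s$ is real and non-zero. It follows that $\mu/\lambda$ is real. It is killed by every $D_\xi$, hence also by every $\bar D_\eta$. This contradicts $h\ne0$.
\end{proof}

\section{Uniqueness of the cohomology algebra}
\begin{proposition}\label{unique}
Let $M$ and $M'$ be complete families of dimension $2n\ge4$ in CY2 categories $\T$ and $\T'$. Let $f:A\to A'$ be an isomorphism of graded algebras with $\varepsilon'f=\varepsilon$ and $f(\nu)=\nu'$. Then $\tau_k(\xi)\mapsto\tau'_k(f\xi)$ extends to an isomorphism $H^*(M,\C)\to H^*(M',\C)$ of bigraded algebras which preserves the class of a point.
\end{proposition}
\begin{proof}
By Lemma \ref{real} and Poincar\'e duality, it suffices to show that the integral of a polynomial in the $\tau_k(\xi)$ depends only on $(A,\varepsilon,\nu)$. The class of a point is the universal polynomial $c_{2n}(-\tau(\nu))$. So we may replace the integral by its non-zero multiple $(\kappa\bar\Delta)^n\Delta^n$.

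By Lemma \ref{formulas}, $\Delta^n$ produces a universal polynomial in $s$ and the $\tau_0(\eta)$ with $\eta\in A^3$. On such polynomials $\kappa\bar\Delta$ is determined by
\[
\kappa\bar\Delta s=-2n,\qquad \kappa\bar\Gamma(s,g)=qg\ \ (g\in H^{0,q}),\qquad
\kappa\bar\Gamma(\tau_0(\eta),\tau_0(\eta'))=\varepsilon(\nu\,\partial_\eta\eta').
\]
Here $\partial_\eta$ is the operator $\kappa\bar D_{\bar\eta}$ on $A=\bigwedge A^1$. It kills $1$ and has scalar anticommutators with $A^1$, so it is a contraction. It sends $\omega$ to $\eta$, and this determines it.
\end{proof}

The group of automorphisms of $(A,\varepsilon)$ acts on $A^2$ as $O(22)$, or through $SL_4\to SO(6)$. So if $\T$ and $\T'$ have the same type, Witt's theorem provides $f$. \emph{We may even prescribe $f$ on a pair of vectors of $A^2$, provided that the two pairs have the same non-degenerate Gram matrix.}

\chapter{Stability conditions}\label{III}
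From now on $\T$ is polarized. In this chapter we construct complete families, determine the central charges that occur in $\Sigma$, and give a criterion for a large class to contain a stable object.

We write $\sigma=(Z,\cP)$. We freely use Bridgeland's deformation theorem, the openness of stability of a fixed object, and the local finiteness of walls \cite{Br1,Br2}. We call $\sigma$ \emph{rational} if $Z(N)\subset\Q+i\Q$. Then $\cP((\phi-1,\phi])$ is noetherian whenever $e^{i\pi\phi}$ has rational direction \cite[Prop.~5.0.1]{AP}. A stable object $E$ has $v^2=\ext^1(E,E)-2$. So $v^2\ge-2$, and $N$ is even.

We also need the following facts about twisted surfaces.
\begin{itemize}
\item[(S1)] Consider the stability conditions for which all skyscrapers are stable of one phase and $Z=(y'+iy,-)$, where $y',y$ span a positive plane. They lie in a single component, the \emph{distinguished} one, and it is a polarization \cite{Br2,HMS,To}.
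\item[(S2)] Let $\sigma$ be in this component. Let $v$ be primitive, with $v^2\ge-2$ in the K3 case and $v^2\ge0$ in the abelian case, and suppose there are no strictly semistable objects of class $v$. Then the moduli space is non-empty, smooth and projective of dimension $v^2+2$ \cite{BM,MYY}.
\item[(S3)] Every isotropic even lattice of signature $(2,1)$ is the lattice $N$ of a twisted K3 surface, and of a twisted abelian surface. To see this, embed it primitively in the Mukai lattice, choose a very general period orthogonal to it, and apply the surjectivity of the period map to $w^\perp/w$ for a primitive isotropic $w\in N$; compare \cite[\S2]{Hu}.
\end{itemize}

\section{Existence of complete families}
\begin{lemma}\label{family}
Suppose that $v^2\ge0$ and $\fM_\sigma(v)\ne\emptyset$, and that every stable object of the same phase and of mass at most $|Z(v)|$ has class proportional to $v$. Replace $v$ by the shortest class on its ray with $\fM_\sigma(v)\ne\emptyset$. Then the components of the moduli space are complete families of dimension $v^2+2$.
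\end{lemma}
\begin{proof}
All objects of $\fM_\sigma(v)$ are stable. So (F1) holds, and the stack is a $\mathbb G_m$-gerbe over a proper algebraic space. Over any base, the identity and the trace split off the outer terms of $\sEnd(E)$. Hence the sheaf $\mathcal Ext^1(E,E)$ is locally free and commutes with base change. So the cotangent sheaf of the moduli space is locally free, and the space is smooth. This is Mukai's theorem, as in \cite{Pe}. To obtain a $\mu_m$-gerbe, trivialize $\det\RHom(G,E)$ for some $G$ with $\chi(G,v)\ne0$.
\end{proof}

\begin{proposition}\label{exist}
Let $\sigma\in\Sigma$ be rational. There is a class $v$ with $v^2\ge0$ and $Z(v)\in\R_{<0}$ such that the hypotheses of Lemma \ref{family} hold on an open subset of $\Sigma$ with $\sigma$ in its closure.
\end{proposition}
\begin{proof}
Put $\mathcal A=\cP((0,1])$ and $\mathcal B=\cP(1)$.

\emph{Step 1: $\mathcal A$ is not a length category.} Suppose that it is. Since $\T$ has a generator, $\mathcal A$ has finitely many simple objects, and their sum $S$ generates $\T$. The dg algebra $\RHom(S,S)$ is smooth, has no negative cohomology, and has semisimple $H^0$. This $H^0$ lifts to a dg module \cite{KN}, which is perfect by smoothness. So there is an object $P\ne0$ with $\Hom(S,P[j])=0$ for $j\ne0$. Its lowest cohomology has a simple subobject, and hence lies in degree $0$. Its highest cohomology has a simple quotient, and hence lies in degree $-2$ by Serre duality. This is absurd.

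\emph{Step 2: $\chi$ is not positive definite on the free abelian group on the simple objects $S_i$ of $\mathcal B$.} Suppose that it is. Then the $S_i$ have independent classes, so there are finitely many. By Step 1 and noetherianity there is a chain $G=G_0\supset G_1\supset\cdots$ in $\mathcal A$ with simple quotients. The numbers $\im Z(G_j)$ stabilize, so we may assume that $Q_j=G/G_j$ lies in $\mathcal B$ for all $j$. It has length $j$. Then $\chi(Q_j,Q_j)$ grows quadratically in $j$. On the other hand
\[
\chi(Q_j,Q_j)\le2\hom(Q_j,Q_j)\le2\hom(G,Q_j)\le2j\max_i\hom(G,S_i).
\]

\emph{Step 3.} It suffices to find an object of $\mathcal B$ with $v^2\ge0$ that is stable for stability conditions arbitrarily near $\sigma$. Indeed, we may then move off the finitely many walls for $v$.

If some $S_i$ has non-negative square, we are done. Otherwise choose a minimal set $S_1,\dots,S_k$ on which $\chi$ is not positive definite. Its classes in $N$ are independent. For a relation would read $d_+=d_-$ with non-zero effective $d_\pm$ of disjoint support, and then $\chi(d_+,d_+)=\chi(d_+,d_-)\le0$, contradicting minimality.

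Let $Q$ be the quiver with $\ext^1(S_i,S_j)$ arrows $i\to j$ for $i<j$. We have $\Ext^2(S_i,S_j)=0$ for $i\ne j$. So the identities and the spaces $\Ext^1(S_i,S_j)$ with $i<j$ form a subalgebra of the minimal $A_\infty$-model, with trivial products. This gives an exact functor $\operatorname{rep}Q\to\mathcal B$ which preserves simple objects and is injective on $\Ext^1$ between them. By induction on length it is fully faithful, and its image is closed under subobjects.

The Tits form of $Q$ is $\chi/2$, so $Q$ contains an extended Dynkin subquiver. A general representation of the latter with the minimal imaginary root as dimension vector is stable, in King's sense, for the defect $\vartheta$. Its class satisfies $v^2\ge0$. Extend $\vartheta$ to $N_\Q$ and perturb $Z$ in the direction $\pm i\vartheta$. The object then becomes stable.
\end{proof}

Rotating $\sigma$, we see in particular that $\rk N\ge2$.

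\section{The Hodge index theorem}
The next lemma is a special case of the results of \cite{AP}. We include a direct proof.

\begin{lemma}\label{curve}
Let $E$ be a family over a smooth projective curve $C$ whose fibres lie in a noetherian heart $\mathcal A$. Let $\pi:C\to\mathbb P^1$ be finite. Then $G_k=R\Gamma(C,E\otimes\pi^*\cO(k))$ lies in $\mathcal A$ for $k\gg0$.
\end{lemma}
\begin{proof}
Each non-zero linear form gives a map $G_k\to G_{k+1}$ with cone in $\mathcal A$. These maps are isomorphisms on $H^i$ for $i\ne0,1$, and epimorphisms on $H^1$. By noetherianity they are also isomorphisms on $H^1$ for $k\gg0$. But in a $\Hom$-finite category a pencil of maps between non-zero objects has a non-invertible member, since endomorphisms have eigenvalues. So these cohomology objects vanish.
\end{proof}

Let $M$ be as in Lemma \ref{family}. Fix a linear section of $K_0(\T)_\Q\to N_\Q$. For $y\in v^\perp\subset N_\Q$ put $\theta(y)=c_1\sHom(y,E)=\tau_1(\nu_y)$. The class $\sHom(y,E)$ has rank zero, so for a curve $C\to M$ we have
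\begin{equation}\label{degree}
\deg_C\theta(y)=-(y,G_k).
\end{equation}
If $n\ge2$ and $\xi\in W$, then \eqref{GW} gives $\Delta^n\tau_1(\xi)^{2n}=(2n)!\,\varepsilon(\xi^2)^ns^n$. Hence
\begin{equation}\label{fujiki}
\int_M\tau_1(\xi)^{2n}=c\,\varepsilon(\xi^2)^n\quad\text{for a constant }c\ne0 .
\end{equation}

Call $\sigma$ \emph{normalized} if $Z=(y'+iy,-)$ for an orthonormal pair $y',y\in N_\R$. The span of this pair is the \emph{plane} of $\sigma$.

\begin{proposition}\label{index}
The lattice $N$ has signature $(2,\rk N-2)$. Every positive plane in $N_\R$ which is not orthogonal to a class of square $-2$ is the plane of a normalized $\sigma\in\Sigma$.
\end{proposition}
\begin{proof}
Let $\sigma$ be rational and lie in an open set as in Proposition \ref{exist}, and let $M$ be the resulting complete family. Define $y\in v^\perp$ by $(y,u)=\im(Z(u)/Z(v))$. By Lemma \ref{curve} and \eqref{degree}, $\theta(y)$ is nef. After moving $\sigma$ we may assume $y^2\ne0$.

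If $v^2=0$, then $\T=D^b(M,\alpha)$ by Lemma \ref{diag}, and $\theta$ identifies $v^\perp/v$ isometrically with $NS(M)_\Q$. So $y^2>0$, and $N$ has the stated signature.

Suppose that $v^2>0$. Apply the Hodge index inequality to the nef class $\theta(y)$ on a projective modification of $M$. By \eqref{fujiki} it shows the following.
\begin{equation}\label{lorentz}
\text{On $\nu_y^\perp\subset W_\R$ the form $\varepsilon$ is definite, of sign opposite to $\varepsilon(\nu_y^2)$.}
\end{equation}
By \eqref{GW}, $\Delta$ kills $\theta(y)^2-\frac{y^2}{2n}sp_2$. So multiplication by $p_2^{n-1}$ kills it too, and
\[
0\le\int\theta(y)^2(p_2\bar p_2)^{n-1}=\frac{y^2}{4n\kappa}\int(p_2\bar p_2)^n .
\]
Thus $\kappa y^2>0$. If $\T$ is a twisted surface, we may apply this in the distinguished component, and we get $\kappa>0$.

Suppose that $\kappa<0$. Then the case $v^2=0$ never occurs, and by \eqref{lorentz} the lattice $N$ has exactly one negative direction. By Proposition \ref{exist} and continuity, $y^2\le0$ whenever $(y,-)=\im Z$ for some $\sigma\in\Sigma$. Rotating a general $\sigma$, we obtain a negative semidefinite plane in $N_\R$, which is impossible.

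Hence $y^2>0$ in all cases, and $N$ has the stated signature. The same rotation argument shows that the real and imaginary parts of a general central charge in $\Sigma$ span a positive plane.

Consider the central charges that span a positive plane with this orientation, not orthogonal to any class of square $-2$. They form a connected set. Over it the map $\sigma\mapsto Z$ is a covering, by \cite[Prop.~8.3]{Br2}. The proof given there uses only the signature of $N$ and the inequality $v^2\ge-2$ for stable objects.
\end{proof}

\section{Realized classes}
We call $u\in N$ \emph{realized} if $\fM_\sigma(u)\ne\emptyset$ for every $\sigma\in\Sigma$.

\begin{lemma}\label{wall}
If $u$ contains a $\sigma$-stable object for one $\sigma\in\Sigma$, then $u$ is realized.
\end{lemma}
\begin{proof}
We follow \cite{Jo,To}. Let $a_\sigma(u)$ be $q^{-u^2/2}$ times the virtual Poincar\'e series of $\fM_\sigma(u)$, where $q$ is that of the affine line. It vanishes only if the stack is empty.

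Fix $\sigma_0$, let $\sigma$ be generic and close to it, and stratify $\fM_{\sigma_0}(u)$ by Harder--Narasimhan type $(u_i)$ with respect to $\sigma$. By Serre duality there is no $\Ext^2$ from a later factor to an earlier one. So a stratum contributes $q^{\sum_{i<j}(u_i,u_j)}$ times the series of $\prod\fM_\sigma(u_i)$. Therefore
\[
a_{\sigma_0}(u)=\sum\prod_i a_\sigma(u_i).
\]
The sum runs over the sets of pairwise non-proportional classes $u_i$ with sum $u$ and with $Z_0(u_i)\in\R_{>0}Z_0(u)$, and it has finitely many non-zero terms. It does not involve the order of the phases. By induction on $|Z_0(u)|$, the value $a_\sigma(u)$ is the same for all generic $\sigma$ near $\sigma_0$.

As $\Sigma$ is connected, it is the same for all generic $\sigma$, and it is non-zero by hypothesis. Finally $\fM_\sigma(u)\subset\fM_{\sigma_0}(u)$ for $\sigma$ near $\sigma_0$.
\end{proof}

For normalized $\sigma$, let $u_-$ be the orthogonal projection of $u\in N_\R$ to $\ker Z$, and put $|u_-|^2=-u_-^2$. Thus $u^2=|Z(u)|^2-|u_-|^2$.

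\begin{proposition}\label{smooth}
Let $\sigma$ be normalized and let $I$ be an open interval of length less than $1/2$. There are $\eta,m_0>0$ with the following property. If $u$ is the class of an object of $\cP(I)$, with $|Z(u)|\ge m_0$ and $|u_-|\le\eta|Z(u)|$, then $u$ contains a $\sigma$-stable object.
\end{proposition}
\begin{proof}
The given object has no negative self-extensions. Take a smooth chart of the stack of such objects, and let $Y$ be a reduced irreducible component through it.

We first show that a very general point $G$ of $Y$ lies in $\cP(I)$. The stacks $\fM_\sigma(w)$ are universally closed. So for each class $w$ and each phase $\ge\sup I$, it is a closed condition on $Y$ to receive a non-zero map from a semistable object of that class and phase. The dual statement holds for phases $\le\inf I$. These countably many closed subsets are proper, since they miss the given object.

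Suppose that $u$ contains no stable object. Then a very general $G$ has a filtration with $l\ge2$ stable factors in $\cP(I)$, of classes $v_1,\dots,v_l$. There are countably many types, and the filtered objects of each type form a bounded family. So a family of filtered objects of one type dominates $Y$.

Let $T\subset\Ext^1(G,G)$ be the image of the tangent space of $Y$ at a general point. Obstruction theory gives $\dim T\ge\ext^1(G,G)-\ext^2(G,G)$. By generic smoothness and the additivity of $2$-forms, the symplectic form on $\Ext^1(G,G)$ has rank at most $\sum(v_j^2+2)$ on $T$. Hence $2\dim T\le\ext^1(G,G)+\sum(v_j^2+2)$. Since $u^2=\ext^1(G,G)-2\ext^2(G,G)$, we obtain
\begin{equation}\label{generic}
u^2\le\sum_j(v_j^2+2).
\end{equation}

By the support property there are $K,\mu>0$ such that $|w_-|\le K|Z(w)|$ and $|Z(w)|\ge\mu$ for all stable classes $w$. Put $m=|Z(u)|$ and $m_j=|Z(v_j)|$. Number the factors so that $m_1$ is largest, and put $m'=\sum_{j\ge2}m_j$. With $c=\cos(\pi|I|)>0$ we have
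\[
m^2\ge\sum m_j^2+2c\sum_{i<j}m_im_j\ge\sum m_j^2+cmm'.
\]
We also have $|(v_1)_-|^2\ge|u_-|^2-2K|u_-|m'$ and $2l\le4m'/\mu$. Together these give
\[
\sum_j(v_j^2+2)\le u^2-\bigl(cm-2K|u_-|-4/\mu\bigr)m' .
\]
For $\eta$ small and $m_0$ large, this contradicts \eqref{generic}.
\end{proof}

\chapter{The classification}\label{IV}
In this chapter we prove Theorems \ref{A} and \ref{B}. We first show how to subtract one realized class from another. We then show that there are enough large realized classes to reach every primitive class in this way.

By Proposition \ref{exist}, Lemma \ref{diag}(2) and Proposition \ref{types}, $\T$ is of K3 type or of abelian type. Call $b\in N$ \emph{admissible} if $b^2\ge-2$ in K3 type, and $b^2\ge0$ in abelian type.

Classes of stable objects are admissible. Indeed, let $\T$ be of abelian type and suppose that $\Ext^1(E,E)=0$. Then $\varepsilon(\nu_E\xi\eta)=\tr(\xi\eta)=0$ for all $\xi,\eta\in A^1$. So $\nu_E=0$ and $\chi(E,E)=0$.

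\section{Adjacent classes}
A pair $(v,b)$ is \emph{adjacent} for $\sigma$ if the following hold.
\begin{itemize}
\item $Z(v)$ and $Z(b)$ have phases $\phi(v)<\phi(b)<\phi(v)+1$.
\item Every stable object with phase in $[\phi(v),\phi(b)]$, and with central charge in the closed parallelogram spanned by $Z(v)$ and $Z(b)$, has class in $L=\Z v+\Z b$.
\end{itemize}
Put $v'=v+b$. For an adjacent pair, all semistable objects of class $v$, $b$ or $v'$ are stable.

\begin{lemma}\label{farey}
Let $(v,b)$ be adjacent. Let $E$, $Q$, $E'$ denote stable objects of classes $v$, $b$, $v'$, with phases in $[\phi(v),\phi(b)]$.
\begin{enumerate}
\item The cone of a non-zero map $E\to E'$ is stable.
\item The middle term of a non-split extension $E\to X\to Q$ is stable.
\end{enumerate}
\end{lemma}
\begin{proof}
Work in the heart $\cP([\phi(v),\phi(v)+1))$, and write central charges as $\alpha Z(v)+\beta Z(b)$. Then $\beta\ge0$ on the heart, and $E$ is a simple object.

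(1) The map is injective. Suppose that its cokernel has a proper stable quotient of phase at most $\phi(b)$. This is also a proper quotient of $E'$, so $0\le\alpha<\beta\le1$. By adjacency it has class $b$, so it is not a proper quotient of the cokernel.

(2) Let $X'$ be a proper stable quotient of $X$ of phase at most $\phi(v')$. It is not a quotient of $Q$, so $E\subset X'$. As $X'/E$ is a quotient of $Q$, we get $0\le\beta\le\alpha\le1$ for $X'$. By adjacency $X'$ has class $v$. Then $X'=E$ and the extension splits.
\end{proof}

Adjacent pairs arise from the following construction. Suppose that $L$ is hyperbolic, $v^2>0$ and $(v,b)>0$. Choose $v''\in L_\R$ of irrational direction close to $v$. Choose a positive $y\in L_\R^\perp$ with $y^\perp\cap N\subset L_\Q$. By Proposition \ref{index} there is a normalized $\sigma_0$ with plane $\langle v'',y\rangle$ such that $Z_0(v),Z_0(b)\in\R_{>0}$. Let $\sigma$ be a small perturbation with $\phi(v)<\phi(b)$. Only finitely many classes of square at least $-2$ have bounded central charge. Hence, for a given open interval $I\ni0$ and $\sigma$ close enough to $\sigma_0$,
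\begin{equation}\label{position}
\begin{gathered}
\text{the stable objects in the definition of adjacency}\\
\text{lie in $\cP_0(I)$ and have classes in $L_\Q$.}
\end{gathered}
\end{equation}

The next result is the heart of the proof.

\begin{proposition}\label{subtract}
Let $(v,b)$ be adjacent for $\sigma\in\Sigma$. Assume that $L$ is non-degenerate, $v^2>0$, $(v,b)>0$, and that $b$ is admissible. If $v$ and $v'=v+b$ are realized, then so is $b$.
\end{proposition}
\begin{proof}
We have $v'^2>0$. Let $M$ and $M'$ be components of the moduli spaces of classes $v$ and $v'$. They are complete families of dimension at least four. Put $k=(v,v')$ and
\[
\zeta=c_{k+1}\bigl(-\sHom(E,E')\bigr)\in H^*(M\times M').
\]
By stability and Serre duality, only $\Hom(E_t,E'_{t'})$ and $\Ext^1(E_t,E'_{t'})$ can be non-zero. If the former always vanishes, then $-\sHom(E,E')$ is the class of a vector bundle of rank $k$, and $\zeta=0$. By Lemmas \ref{farey}(1) and \ref{wall}, it therefore suffices to prove $\zeta\ne0$.

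The class $\zeta$ is unchanged by twisting. By \eqref{RR} it is a universal polynomial in tautological classes. By Proposition \ref{unique} and the remark following it, its vanishing depends only on the type of $\T$ and the Gram matrix of $v,v'$. So we may replace $\T$ by any twisted surface of the same type that has an adjacent pair with this Gram matrix.

To find one, apply (S3) to $L\oplus\Z g$, with $g^2=-j^2h^2$ for some $h\in L$ and some integer $j>0$. This lattice contains the isotropic vector $jh+g$.
\begin{itemize}
\item If $L$ is hyperbolic, take $h^2<0$, and choose $\sigma$ as in \eqref{position}.
\item If $L$ is positive definite, take $h\ne0$ and $j\gg0$, and let $\sigma$ have plane $L_\R$. Then every class of square at least $-2$ with central charge in the parallelogram lies in $L$. If the orientation gives $\phi(v)>\phi(b)$, replace the surface and the classes by their derived duals.
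\end{itemize}
In both cases $(v,b)$ is adjacent. By (S2), the moduli spaces $M$, $M'$, $M''$ of classes $v$, $v'$, $b$ on this surface are non-empty and projective.

Let $Y\subset M\times M'$ be the locus where $\Hom(E_t,E'_{t'})\ne0$. It is the degeneracy locus of a map of twisted vector bundles, of expected codimension $k+1$. It is non-empty by Lemma \ref{farey}(2), because $\chi(b,v)<0$.

By Lemma \ref{farey}(1), $Y$ is the projection of the set of triples in $M\times M'\times M''$ that fit into a non-split triangle $E\to E'\to Q$. By the additivity of $2$-forms, this constructible set is isotropic for the symplectic form with signs $(+,-,+)$. Hence
\[
\dim Y\le\tfrac12(v^2+v'^2+b^2)+3=\dim M+\dim M'-(k+1).
\]
So $Y$ has the expected codimension. By the Porteous formula, $\zeta$ is the class of a non-zero effective cycle on a projective variety. Thus $\zeta\ne0$.
\end{proof}

\section{Cones of realized classes}
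Let $N^+=\{u\in N_\R:u^2>0\}$. Let $\Lambda\subset N$ have finite index, and let $U\subset N^+$ be a non-empty open cone. We call $(U,\Lambda)$ \emph{good} if all sufficiently long vectors of $U\cap\Lambda$ are realized.

For normalized $\sigma$ and an open interval $I$ of length less than $1/2$, let $\Lambda_I$ be the subgroup and $K_I$ the convex cone generated by the classes of objects of $\cP(I)$.

\begin{lemma}\label{cone}
Suppose that $\Lambda_I$ has finite index and that $K_I$ contains a vector $u\ne0$ in the plane of $\sigma$. Then $(U,\Lambda_I)$ is good for some $U$. If $u$ is interior to $K_I$, we can take $U\ni u$.
\end{lemma}
\begin{proof}
Choose finitely many classes from $\cP(I)$ which generate $\Lambda_I$ and whose cone $K$ contains $u$, as an interior point in the second case. Let $U\subset N^+$ be an open cone whose closure, apart from $0$, lies in the interior of $K$ and in the region $|w_-|<\eta|Z(w)|$. The semigroup generated by the chosen classes contains a translate of $K\cap\Lambda_I$. So it contains all long vectors of $U\cap\Lambda_I$. Now apply Proposition \ref{smooth} and Lemma \ref{wall}.
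\end{proof}

\begin{lemma}\label{good}
If some $v$ with $v^2>0$ is realized, then a good pair exists.
\end{lemma}
\begin{proof}
Choose a rational positive $y\in v^\perp$ which is not orthogonal to any class $w\notin\Q v$ with $w^2\ge-2$ and $|(w,v)|\le v^2$. This excludes a locally finite set of hyperplanes. Let $\sigma$ be normalized with plane $\langle v,y\rangle$. Then Lemma \ref{family} gives a complete family $M$ with $n\ge2$. Let $I$ contain its phase.

Up to the action of $\widetilde{GL}_2^+(\R)$, $\sigma$ is rational. So there are two noetherian hearts which contain the family and whose intersection lies in $\cP(I)$. By Lemma \ref{curve}, the objects $G_k$ attached to any curve in $M$ lie in $\cP(I)$ for $k\gg0$.

Let $w\in N$ be orthogonal to $\Lambda_I$. Then $w\in v^\perp$, and $\theta(w)$ is numerically trivial by \eqref{degree}. By \eqref{fujiki} we get $w=0$. So $\Lambda_I$ has finite index, and Lemma \ref{cone} applies with $u=v$.
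\end{proof}

\begin{theorem}\label{all}
If some class of positive square is realized, then every primitive admissible class is realized.
\end{theorem}
\begin{proof}
Choose $\Lambda$ maximal among the lattices occurring in good pairs. Let $\Omega$ be the union of the cones $U$ for which $(U,\Lambda)$ is good. We first observe the following.
\begin{itemize}
\item[($*$)] If the plane of a normalized $\sigma$ contains a vector $u\in\Omega$ with phase in $I$, then $\Lambda_I=\Lambda$.
\end{itemize}
Indeed, the long vectors of $\Lambda$ near the ray of $u$ are classes from $\cP(I)$. They generate $\Lambda$, and $u$ is interior to their cone. So $\Lambda_I\supset\Lambda$, and equality follows from Lemma \ref{cone} and maximality.

Once we know that $\Omega=N^+$, ($*$) shows that $\Lambda$ contains all stable classes of a normalized $\sigma$, so that $\Lambda=N$.

\emph{Case $\rk N\ge3$.} Let $b$ be admissible and primitive in $\Lambda$. Suppose that some $u\in\Omega$ spans a hyperbolic plane with $b$ and has $(u,b)>0$. We claim that $b$ is realized.

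The group $\Lambda/\Z b$ has rank at least two. So there are arbitrarily long $v\in\Lambda$, arbitrarily close in direction to $u$, with primitive image in $\Lambda/\Z b$. For such $v$, both $v$ and $v+b$ are realized, $(v,b)>0$, and $L=\Z v+\Z b$ is hyperbolic and primitive in $\Lambda$. Choose $\sigma_0$ and $\sigma$ as in \eqref{position}, with $v''\in\Omega$. By ($*$) the classes from $\cP_0(I)$ lie in $\Lambda$. Since $L_\Q\cap\Lambda=L$, the pair $(v,b)$ is adjacent. Proposition \ref{subtract} proves the claim.

Say that $u,b\in N^+$ are \emph{linked} if they span a hyperbolic plane and $(u,b)>0$. This is an open symmetric relation, and every vector is linked to some other. As $N^+$ is connected, any two vectors are joined by a chain of links. Positive multiples of realized classes are realized, so by the claim $\Omega$ is closed under links. Hence $\Omega=N^+$ and $\Lambda=N$. The claim now applies to every primitive admissible $b$.

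\emph{Case $\rk N=2$.} Here $N$ is positive definite, and $\Sigma$ is a single orbit of $\widetilde{GL}_2^+(\R)$. Fix a normalized $\sigma$. By Proposition \ref{exist} the phases of stable objects are dense. So every vector with phase in $I$ is interior to $K_I$. By ($*$) and Lemma \ref{cone}, if one such vector lies in $\Omega$ then all of them do. Hence again $\Omega=N^+$ and $\Lambda=N$.

Given a primitive $b$, complete it to a positively oriented basis $(w,b)$, and put $v=w+jb$ with $j\gg0$. Then $v$ and $v+b$ are realized and $(v,b)>0$. The pair is adjacent because $L=N$. Now apply Proposition \ref{subtract}.
\end{proof}

\section{Proof of Theorems A and B}
\begin{proof}[Proof of Theorem \ref{B}]
Part (1) was shown at the start of this chapter and in Proposition \ref{index}.

For (2), we have seen that the condition is necessary. For generic $\sigma$, a semistable object of primitive class is stable. So Theorem \ref{all} proves sufficiency if some class of positive square is realized. Otherwise Proposition \ref{exist} gives a two-dimensional complete family. Then $\T$ is a twisted surface whose skyscrapers are stable of one phase on an open subset of $\Sigma$. By the proof of Proposition \ref{index} and by (S1), $\Sigma$ is the distinguished component, and (S2) applies.

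For (3), the components are complete families by Lemma \ref{family}. The two varieties in the statement are complete families of ideal sheaves, twisted by line bundles of degree zero in the abelian case. Now apply Proposition \ref{unique}. The resulting isomorphism preserves Chern classes, because $\ch T_M=2-\ch\sEnd(E)$ is given by \eqref{RR}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
On a twisted surface the class of a point is isotropic. Conversely, let $v$ be primitive and isotropic. By Theorem \ref{B} and Lemma \ref{family} there is a complete family of dimension two. So $\T$ is a twisted surface by Lemma \ref{diag}(2).

If $\rk N\ge5$, then $N$ is indefinite by Theorem \ref{B}. It is therefore isotropic by Meyer's theorem.
\end{proof}

\chapter{Applications}\label{V}
In this chapter we apply the classification to subcategories of varieties and prove Theorem \ref{C}.

\section{Hodge classes}
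Let $\T\subset D^b(X)$ be an admissible CY2 subcategory, with $X$ smooth and projective. By \cite[\S5]{Pe}, $K^{\mathrm{top}}_*(\T)_\Q$ is a direct summand of $H^*(X,\Q)$ of dimension $\dim A$, on which the Euler pairing is non-degenerate. Its even part $V$ is a Hodge structure of weight zero with Hodge numbers $1,\dim A^2,1$. In a family these form a variation of Hodge structure.

\begin{lemma}\label{hodge}
If $\T$ admits a polarization, then the pairing on $V^{0,0}_\R$ is indefinite, and the Hodge classes in $V$ form a space isometric to $N_\Q$, spanned by classes of objects.
\end{lemma}
\begin{proof}
By Theorem \ref{B} there is a moduli space $M$ of stable objects which is a complete family with $n\ge2$. For $\gamma\in K_*^{\mathrm{top}}(\T)_\Q$ put
\[
u(\gamma)=\mathrm{pr}_{M*}\bigl(\ch(\gamma^\vee)\ch(E)\operatorname{td}X\bigr),
\]
twisted as in Chapter \ref{II}. By Grothendieck--Riemann--Roch, $\ch F$ is the image of the Euler copairing under $u^\vee\otimes u$. By \eqref{RR} and Lemma \ref{real}, this tensor has rank $\dim A$. Hence $u_\C$ is injective with image $\tau(A)$. It identifies $V_\C$ with $A^{\mathrm{even}}$, compatibly with the pairings, the gradings and conjugation. The first claim now follows from \eqref{lorentz}.

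Let $\gamma$ be a Hodge class orthogonal to all objects of $\T$, and let $\xi\in A^2$ correspond to it. Then $\xi\in W$. As in \eqref{degree}, the rational $(1,1)$-class $\tau_1(\xi)$ has degree zero on every curve, so it vanishes. By \eqref{GW} we get $\xi=0$. Thus the Hodge classes inject into the dual of the span of the classes of objects. This proves the second claim.
\end{proof}

\section{Families}
\begin{proof}[Proof of Theorem \ref{C}]
We use the standard density argument for Noether--Lefschetz loci, as in \cite{Og}. Fix $t_0\in B$ and trivialize $V$ near $t_0$. Let the holomorphic section $p(t)$ span $V_t^{1,-1}$. The line $\C p(t)$ is not constant near $t_0$.

By Lemma \ref{hodge}, the real isotropic vectors span $V^{0,0}_{t_0}$. For one of them, say $w_0$, the function $(w_0,p(t))$ is not identically zero. Otherwise the isotropic vector $p(t)$ would stay in the span of $p(t_0)$ and $\overline{p(t_0)}$, and its line would be constant.

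The space $V$ is indefinite of dimension $8$ or $24$. So it has rational isotropic vectors, and they are dense among the real ones. Choose one, $w$, close to $w_0$. Since $(w_0,p(t_0))=0$, Hurwitz's theorem shows that $(w,p(t))$ vanishes at some $t$ close to $t_0$.

Then $w$ is an isotropic Hodge class of $\T_t$. By Lemma \ref{hodge} the numerical Grothendieck group of $\T_t$ is isotropic. By Theorem \ref{A}, $\T_t$ is a twisted surface.
\end{proof}

\backmatter
\end{document}
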